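\documentclass[11pt,leqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Recovery of smooth elastic profiles from\\
one arc of a Rayleigh dispersion curve}
\author{Claude}
\date{Autonomous unpublished manuscript}
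\maketitle

\begin{abstract}
In this paper, we prove that the dispersion of a single Rayleigh mode,
on an arbitrarily short band of wavenumbers, determines the density and
both Lam\'e parameters as functions of depth, up to a common constant
factor. We treat two classes of isotropic media. The first consists of
an arbitrary smooth layer over a faster homogeneous half space. Here,
the observed arc must not be algebraic, which excludes at most finitely
many branches. The second is a residual set in the space of all smooth
media that are homogeneous at depth. Here, every arc is allowed. No
amplitudes are used and no monotonicity is assumed. The proofs rest on
the analytic continuation of the dispersion relation: we show that the
conversion between \textit{P} and \textit{S} waves joins guided and
leaky modes into one irreducible complex curve. Finally, we construct an
infinite-dimensional family of media that have the same fundamental Love
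dispersion curve.
\end{abstract}

\section{Introduction}

We study the inverse problem for Rayleigh waves in an isotropic elastic
half space whose parameters depend on depth. De Hoop, Iantchenko,
Nakamura and Zhai \cite{dHINZ} showed that surface waves are governed by
effective Hamiltonians, which are the eigenvalues of an ordinary
differential operator in the depth variable. The graphs of these
Hamiltonians are the dispersion curves. We ask whether they determine
the medium.

We give two affirmative answers, and both use only an arc of one curve.
In the first (Theorem~\ref{thm:layer}), the density and the Lam\'e
parameters are arbitrary smooth functions in a layer of unknown
thickness. The layer lies on an unknown homogeneous half space which is
faster than the foot of the layer and at least as dense
(Assumption~\ref{ass:jump}). This is the usual model of a crust over a
mantle, or of sediments over bedrock. Two such media that share a
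non-algebraic arc agree up to a constant factor, which no dispersion data
can detect. Algebraic arcs are confined to finitely many branches, so the
full discrete spectrum always determines the medium within this class. In
the second answer (Theorem~\ref{thm:smooth}), the media are globally
smooth and constant at depth, as in \cite{dHINZ}. In a dense $G_\delta$
subset of this class, two media that share any arc agree up to a constant
factor.

Dispersion curves have been inverted numerically since the work of Dorman
and Ewing \cite{DE}. Early studies of uniqueness are due to Gerver and
Kazhdan \cite{GK} for Love waves and to Glasko \cite{Gl} for Rayleigh
waves; we have not been able to consult these two papers. Colin de
Verdi\`ere \cite{CdV1,CdV2} recovered a scalar profile from the
semiclassical spectrum. De Hoop, Iantchenko, van der Hilst and Zhai
\cite{Love,Rayleigh} extended his method to elasticity. They recover one
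function, the \textit{S}-wave speed, from the high-frequency asymptotics
of all modes. For Rayleigh waves they assume that Poisson's ratio is a
known constant. De Hoop, Garnier, Iantchenko and Ricaud \cite{dHGIR}
treated Love waves in piecewise constant media, and suggested that
Rayleigh waves might give the density and both Lam\'e parameters. In a
different line of work, Markushevich \cite{Ma}, Beals, Henkin and
Novikova \cite{BHN} and de Hoop and Iantchenko \cite{dHI} studied the
recovery of several parameters at fixed frequencies. Their data are
matrix-valued functions, such as the Jost function, and include amplitude
information.

Our starting point is that the Rayleigh determinant is an entire function
of the two vertical wavenumbers of the half space. An arc of a dispersion
curve determines the irreducible component of the zero set that contains
it. We show that this component is the whole zero set, apart from an
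algebraic curve. To see this, we go far from the observed arc, to leaky
modes at high frequency and near normal incidence. There the \textit{P}
and \textit{S} travel times serve as coordinates, and the zero set is
close to a doubly periodic curve which is connected because of mode
conversion. The use of irreducibility in spectral problems goes back to
the theory of Bloch and Fermi varieties; see Kn\"orrer and Trubowitz
\cite{KT} and Gieseker, Kn\"orrer and Trubowitz \cite{GKT}. The passage
from the zeros of a Jost function to scattering data is familiar from
inverse resonance theory \cite{Ko}.

We note three limitations. The argument uses analytic continuation and
gives no stability estimate. We do not know whether algebraic Rayleigh
arcs occur under Assumption~\ref{ass:jump}. In the globally smooth class,
both media must belong to the residual set.

The paper is organized as follows. In Section~\ref{sec:2}, we introduce
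the Rayleigh determinant and the reflection matrix. In
Section~\ref{sec:3}, we describe the components of the complex dispersion
curve. In Section~\ref{sec:4}, we recover a smooth medium from one
reflection coefficient. We treat a layer over a half space in
Section~\ref{sec:5}, and globally smooth media in Section~\ref{sec:6}.
Finally, in Section~\ref{sec:7}, we give the example for Love waves.
Some facts about analytic curves are collected in Appendix~\ref{app}.

\section{The Rayleigh system and its determinant}\label{sec:2}

A \emph{medium} is a triple $m=(\lambda,\mu,\rho)$ of real functions of
$Z\le0$, with $\mu>0$, $3\lambda+2\mu>0$ and $\rho>0$, which is
$C^\infty$ on an interval $[Z_I,0]$ and equal to a constant $m_I$ for
$Z<Z_I$. The wave speeds are $c_P=\sqrt{(\lambda+2\mu)/\rho}$ and
$c_S=\sqrt{\mu/\rho}$. The subscripts $0$, $1$ and $I$ refer to the
surface, the foot of the layer and the half space, respectively.

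For displacements $(\ii u_1,0,u_3)e^{\ii(kx_1-\omega t)}$, the elastic
wave equation is the following system for the continuous vector
$y=(u,\tau)=(u_1,u_3,\tau_1,\tau_3)$:
\begin{equation}\label{sys}
\begin{aligned}
u_1'&=-ku_3+\frac{\tau_1}{\mu},&
\tau_1'&=\Big(\frac{4\mu(\lambda+\mu)}{\lambda+2\mu}k^2-\rho\omega^2\Big)u_1
 -\frac{k\lambda}{\lambda+2\mu}\tau_3,\\
u_3'&=\frac{k\lambda u_1+\tau_3}{\lambda+2\mu},\qquad&
\tau_3'&=k\tau_1-\rho\omega^2u_3 .
\end{aligned}
\end{equation}
A solution is \emph{traction free} if $\tau(0)=0$. For $\rho\equiv1$,
$k=|\xi|$ and $\omega^2=\Lambda$, this is the eigenvalue problem of
\cite[Section~5.1]{dHINZ}.

We let $\mathcal D(m)$ be the set of $(k,\omega)$ with
$0<\omega<c_{S,I}k$ for which there is a nonzero traction-free solution
in $L^2(\R^-)$. It does not change when $m$ is multiplied by a positive
constant. An \emph{arc} is the graph of a real-analytic function
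$\omega(k)$ on an open interval. It is \emph{algebraic} if a nonzero
polynomial in $(k,\omega)$ vanishes on it. In Section~\ref{sec:5} we
invoke

\begin{assumption}\label{ass:jump}
At the foot of the layer,
\[
c_{P,1}<c_{P,I},\qquad c_{S,1}<c_{S,I},\qquad \rho_1\le\rho_I,\qquad
c_{P,1}\ne c_{S,I}.
\]
\end{assumption}

\noindent
Then the four speeds are distinct, $\mu_1<\mu_I$, and both impedances
$\rho c_P$ and $\rho c_S$ jump.

\subsection{Plane waves}

We use the bilinear symplectic form
$[y,\tilde y]=u\cdot\tilde\tau-\tau\cdot\tilde u$. If $y$ and $\tilde y$
solve \eqref{sys} for media $m$ and $\tilde m$, then
\begin{equation}\label{rec}
[y,\tilde y]'=\cE_{\tilde m-m}(u,\tilde u),
\end{equation}
where
\[
\cE_m(u,v)=\lambda(u_3'-ku_1)(v_3'-kv_1)+2\mu(k^2u_1v_1+u_3'v_3')
+\mu(u_1'+ku_3)(v_1'+kv_3)-\rho\omega^2u\cdot v .
\]
In a homogeneous medium, let $a^2=k^2-\omega^2/c_P^2$,
$b^2=k^2-\omega^2/c_S^2$ and $g=2\mu k^2-\rho\omega^2$. Then
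$e^{aZ}e_P(a)$ and $e^{bZ}e_S(b)$ are solutions, where
\[
e_P(a)=(k,a,2\mu ka,g),\qquad e_S(b)=(b,k,g,2\mu kb).
\]
We have $[e_P,e_S]=0$, $[e_P(-a),e_P(a)]=2a\rho\omega^2$ and
$[e_S(-b),e_S(b)]=2b\rho\omega^2$. The determinant of the two tractions
is
\[
\cR(a,b)=4\mu^2k^2ab-g^2 .
\]
For $\dot m=(\dot\lambda,\dot\mu,\dot\rho)$, the values of $\cE_{\dot m}$
on pairs of these plane waves, at $Z=0$, are
\begin{equation}\label{gamma}
\begin{aligned}
\gamma_{PP}&=\dot\lambda\,\omega^4c_P^{-4}+2\dot\mu(k^2+a^2)^2
 -\dot\rho\,\omega^2(k^2+a^2),\\
\gamma_{SS}&=\dot\mu\big(4k^2b^2+(k^2+b^2)^2\big)-\dot\rho\,\omega^2(k^2+b^2),\\
\gamma_{PS}&=k(a+b)\big(2\dot\mu(k^2+ab)-\dot\rho\,\omega^2\big).
\end{aligned}
\end{equation}

From now on $a,b,e_P,e_S$ belong to the half space, and
$a_1,b_1,e_{P,1},e_{S,1}$ to the homogeneous medium $m_1$. We put
\begin{gather*}
M=2(\mu_I-\mu_1)k,\qquad U=kM+\rho_1\omega^2,\qquad V=kM-\rho_I\omega^2,\\
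W=k\big(kM-(\rho_I-\rho_1)\omega^2\big),\qquad K=WM-UV=\rho_1\rho_I\omega^4 .
\end{gather*}
Then
\begin{equation}\label{brackets}
\begin{aligned}
{}[e_{P,1}(a_1),e_P(a)]&=aU+a_1V,\qquad&[e_{P,1}(a_1),e_S(b)]&=W+Ma_1b,\\
[e_{S,1}(b_1),e_P(a)]&=W+Mab_1,&[e_{S,1}(b_1),e_S(b)]&=bU+b_1V .
\end{aligned}
\end{equation}
The determinant of this matrix is the Stoneley determinant,
\begin{equation}\label{stoneley}
\Sigma(a_1,b_1;a,b)=abU^2+a_1b_1V^2-W^2-aba_1b_1M^2-K(ab_1+a_1b).
\end{equation}
Under Assumption~\ref{ass:jump}, the quantities $k,a,b,a_1,b_1$ are
square roots of five pairwise non-proportional linear forms in
$(k^2,\omega^2)$. Hence a rational identity between them that holds on an
open set remains true when the sign of any one of them is changed. We use
this repeatedly.

\subsection{The Rayleigh determinant and the reflection matrix}

Let $y^P$ and $y^S$ be the solutions of \eqref{sys} that equal $e_P(a)$
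and $e_S(b)$ at $Z_I$. Let $\tau^P$ and $\tau^S$ be their tractions at
$Z=0$. The \emph{Rayleigh determinant} is
\[
\Delta=\det(\tau^P,\tau^S).
\]
It is even in $k$, and $k^2$ and $\omega^2$ are linear combinations of
$a^2$ and $b^2$. Thus $\Delta=\Delta(a,b)$ is an entire function on
$\C^2$. It is real on $\R^2$ and, by Gronwall's inequality, of
exponential type. Its zeros with $a>b>0$ correspond to the points of
$\mathcal D(m)$. It vanishes on the line $a=b$, where $e_P$ and $e_S$ are
parallel. Near the origin $\tau'=\mathcal O(|(a,b)|^3)$, so that
\begin{equation}\label{origin}
\Delta=\cR(a,b)+\mathcal O(|(a,b)|^5).
\end{equation}

The values at $Z_I$ of the traction-free solutions form a Lagrangian
plane $\cN\subset\C^4$. The \emph{reflection matrix} $\sS$ is defined by
requiring that $\cN$ be spanned by
\[
e_P(-a)+\sS_{11}e_P(a)+\sS_{21}e_S(b),\qquad
e_S(-b)+\sS_{12}e_P(a)+\sS_{22}e_S(b).
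\]
Then $a\sS_{12}=b\sS_{21}$, and Cramer's rule gives
\begin{equation}\label{SDelta}
\sS_{11}=-\frac{\Delta(-a,b)}{\Delta(a,b)},\qquad
\sS_{22}=-\frac{\Delta(a,-b)}{\Delta(a,b)},\qquad
\det\sS=\frac{\Delta(-a,-b)}{\Delta(a,b)} .
\end{equation}

\section{Characterization of the complex dispersion curve}\label{sec:3}

In this section the medium satisfies either Assumption~\ref{ass:jump}, in
which case we put $n=0$, or the following assumption, which is needed in
Section~\ref{sec:6}.

\begin{assumption}\label{ass:n}
For some $n\ge1$, the medium is $C^{n-1}$ across $Z_I$, and the one-sided
derivative $\dot m=m^{(n)}(Z_I)$ satisfies $\dot\rho=0$ and
$\dot\mu(\dot\lambda+2\dot\mu)<0$.
\end{assumption}

\subsection{Asymptotics near normal incidence}

Let $p=k/\omega$ be small and complex. We set
\[
\eta_P(Z)=(c_P^{-2}-p^2)^{1/2},\qquad
T_P(p)=\int_{Z_I}^0\eta_P\,\rmd Z,\qquad \theta_P=\omega T_P(p),
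\]
and likewise for $S$. The local exponents are $a(Z)=-\ii\omega\eta_P$ and
$b(Z)=-\ii\omega\eta_S$. We write
\[
X=\omega^{-n/2}e^{\ii\theta_P},\quad Y=\omega^{-n/2}e^{\ii\theta_S},\quad
\sT=\operatorname{diag}(X,Y),\quad
\Theta=\int_{Z_I}^0\big(|\Re a(Z)|+|\Re b(Z)|\big)\rmd Z .
\]

\begin{lemma}\label{lem:wkb}
There are symmetric $2\times2$ matrices $R(p)$, $r(p)$ and a nonvanishing
function $\delta(p)$, all holomorphic near $p=0$, such that for every
$N$, as $|\omega|\to\infty$ in $\C$,
\begin{equation}\label{wkb}
\Delta=\delta\,\omega^4e^{-\ii(\theta_P+\theta_S)}
\Big\{F_p(X,Y)+\mathcal O(|\omega|^{-1})(1+|X|^2)(1+|Y|^2)\Big\}
+\mathcal O(|\omega|^{-N}e^{\Theta}).
\end{equation}
Here,
\[
F_p=\det(I-\sT R\sT r)=1-R_{11}r_{11}X^2-2R_{12}r_{12}XY-R_{22}r_{22}Y^2
+\det(Rr)X^2Y^2 .
\]
\end{lemma}

\begin{proof}
After $\tau$ is divided by $\omega$, \eqref{sys} becomes
$y'=\omega A(Z,p)y$, and $A$ has four distinct eigenvalues. Let $E_0$ be
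the frame of local eigenvectors $e_P(\pm a)/\sqrt{a\rho}$,
$e_S(\pm b)/\sqrt{b\rho}$, scaled by a common power of $\omega$. The
involution $(u_1,u_3,\tau_1,\tau_3)\mapsto(u_1,-u_3,-\tau_1,\tau_3)$
reverses the bracket and exchanges the two eigenvectors of each pair, up
to sign. Their bracket is constant, so $E_0^{-1}E_0'$ has zero diagonal.

The standard diagonalization \cite{Wa} gives frames
$E=E_0(I+\sum_j\omega^{-j}B_j)$, with finitely many off-diagonal $B_j$,
in which the system is diagonal up to any prescribed power of
$\omega^{-1}$. The diagonal entries are
$\pm a(Z)+\mathcal O(\omega^{-1})$ and $\pm b(Z)+\mathcal O(\omega^{-1})$.
The determinant $\Delta$ is a component of $y^P\wedge y^S$. By Gronwall's
inequality in $\bigwedge^2\C^4$, dropping the off-diagonal remainder
changes it by $\mathcal O(|\omega|^{-N}e^\Theta)$.

Let $w_\pm\in\C^2$ be the coordinates belonging to the exponents
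$\pm(a,b)$. The condition $\tau(0)=0$ reads
$w_+=(R+\mathcal O(\omega^{-1}))w_-$. At $Z_I$, the span of $y^P$ and
$y^S$ is a graph
\begin{equation}\label{graph}
w_-=\omega^{-n}\big(r+\mathcal O(\omega^{-1})\big)w_+ .
\end{equation}
For $n=0$ this holds because $\Sigma\ne0$ at $k=0$. For $n\ge1$, $E_0'$
vanishes to order $n-1$ at $Z_I$. With $D_0=E_0^{-1}AE_0$, the recursion
for the $B_j$ gives $B_j(Z_I)=0$ for $j<n$, and $B_n(Z_I)$ is
$-(\operatorname{ad}D_0)^{-n-1}$ applied to the off-diagonal part of
$E_0^{-1}A^{(n)}E_0$. By \eqref{rec}, this yields \eqref{graph}, and
\begin{equation}\label{born}
(r_{11},r_{12},r_{22})\ \text{ is a nonzero multiple of }\
\Big(\frac{\gamma_{PP}}{a(2a)^{n+1}},\
\frac{\gamma_{PS}}{\sqrt{ab}\,(a+b)^{n+1}},\
\frac{\gamma_{SS}}{b(2b)^{n+1}}\Big).
\end{equation}
The matrices $R$ and $r$ are symmetric because the two planes are
Lagrangian. Propagating \eqref{graph} to the surface with the diagonal
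system gives \eqref{wkb}.
\end{proof}

For a symmetric matrix $R$ we write $w(R)=R_{12}^2/(R_{11}R_{22})$. This
number measures the strength of mode conversion.

\begin{lemma}\label{lem:nondeg}
For all small $p>0$, the numbers $R_{11}r_{11}$, $R_{22}r_{22}$,
$\det(Rr)$ and $w(R)-w(r)$ are nonzero.
\end{lemma}

\begin{proof}
At $p=0$ both matrices are diagonal and invertible. By analyticity, it
remains to show that $w(R)\not\equiv w(r)$.

Let $y_1,y_2$ span one of the two planes, and let $x_{\pm\pm}$ be the
determinant of their brackets with the local eigenvectors $e_P(\pm a)$
and $e_S(\pm b)$. Then $1-w=x_{++}x_{--}/(x_{+-}x_{-+})$. At the surface,
$x_{\pm\pm}=\cR(\pm a_0,\pm b_0)$. With $\sigma_0=a_0b_0$, this gives
\begin{equation}\label{wR}
w(R)=\frac{16\mu_0^2g_0^2k^2\sigma_0}{(g_0^2+4\mu_0^2k^2\sigma_0)^2},\qquad
\frac1{w(R)}-\frac12
=\frac{g_0^4+16\mu_0^4k^4\sigma_0^2}{16\mu_0^2g_0^2k^2\sigma_0}.
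\end{equation}

Let $n\ge1$, let $\omega$ be real and let $p>0$ be small. Then
$\sigma_0<0$, so $w(R)<0$. By \eqref{gamma} and Assumption~\ref{ass:n},
$\gamma_{PS}$ is imaginary and $\gamma_{PP}\gamma_{SS}<0$. Hence
$w(r)\ge0$ by \eqref{born}.

Let $n=0$, and put $\sigma=ab$ and $\sigma_1=a_1b_1$. Now
$x_{\pm\pm}=\Sigma(\pm a_1,\pm b_1;a,b)$. From \eqref{stoneley} and
$K=WM-UV$ we obtain
\[
x_{++}x_{--}=Q-2\sigma_1(VW-\sigma UM)^2,\qquad
x_{+-}x_{-+}=Q+2\sigma_1(VW-\sigma UM)^2,
\]
where
$Q=(\sigma U^2-W^2)^2+\sigma_1^2(V^2-\sigma M^2)^2-K^2(a^2b_1^2+a_1^2b^2)$.
Therefore
\[
\frac1{w(r)}-\frac12=\frac{q}{4\sigma_1},\qquad
q=\frac{Q}{(VW-\sigma UM)^2}.
\]
If $w(r)\equiv w(R)$, then \eqref{wR} shows that $q^2$ is rational in
$(k^2,\omega^2)$. So $q$ is even or odd in $\sigma$. At $k=0$,
\[
Q=(a^2U^2-a_1^2V^2)(b^2U^2-b_1^2V^2)\ne0 .
\]
Thus, for real $\omega$ and small real $p\neq0$, $q$ has the same sign
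for $\sigma$ and $-\sigma$, and it is not odd. Next consider the line
$U=0$ with $k$ real. There $\omega^2<0$ and $VW\ne0$, and the odd part of
$q$ is $-2\sigma\sigma_1^2M^2/W^2\ne0$. So $q$ is not even.
\end{proof}

\subsection{Connectedness}

\begin{lemma}\label{lem:model}
For $p$ as in Lemma~\ref{lem:nondeg}, the curve
$\mathcal V=\{\vartheta\in\C^2:F_p(e^{\ii\vartheta_1},e^{\ii\vartheta_2})=0\}$
is connected. Moreover, for some $c>0$,
\begin{equation}\label{lower}
|F_p|+|X\partial_XF_p|+|Y\partial_YF_p|\ge c(1+|X|^2)(1+|Y|^2).
\end{equation}
\end{lemma}

\begin{proof}
Let $s$ and $t$ be suitable complex translates of
$\vartheta_1+\vartheta_2$ and $\vartheta_1-\vartheta_2$. Then
\[
\frac{F_p}{2XY}=A\cos s-B\cos t-C,
\]
with $A^2=\det(Rr)$, $B^2=R_{11}R_{22}r_{11}r_{22}$ and $C=R_{12}r_{12}$.
The product of the four numbers $C\pm A\pm B$ is
\[
(A^2-B^2-C^2)^2-4B^2C^2=B^4\big(w(R)-w(r)\big)^2\ne0 .
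\]
Hence $\rmd F_p\ne0$ on $\mathcal V$. The closure of $\{F_p=0\}$ in
$\mathbb P^1\times\mathbb P^1$ avoids the four corners and crosses the
four boundary lines transversally. Compactness gives \eqref{lower}.

The curve is $\cos s=h(t)$, where $h=(B\cos t+C)/A$. The two critical
values of $h$ differ from $\pm1$. We join $-1$ to $1$ by a simple smooth
path $J$ that avoids them, and lift it under $h$ to a path $J'$. The part
of $\mathcal V$ over $J'$ is homeomorphic to $\cos^{-1}(J)$. This set is
connected, because $J$ is isotopic to $[-1,1]$ with fixed endpoints.
Paths in the $t$-plane lift to $\mathcal V$, so every point of
$\mathcal V$ can be joined to this part.
\end{proof}

To compare media with different half spaces, we work on a cover of
$\C^2$. Let $v_1,\dots,v_L$ be distinct positive numbers that include
$c_{P,I}$ and $c_{S,I}$. We set
\[
\cX=\{\kappa\in\C^L:\ \kappa_i^2=k^2-\omega^2/v_i^2\ (1\le i\le L)
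\text{ for some }(k^2,\omega^2)\in\C^2\}.
\]
This is a cone over a smooth connected projective curve, and $\cX=\C^2$
if $L=2$. We call its lines through the origin \emph{generators}, and we
view $\Delta$ as a function on $\cX$. By a component we always mean an
irreducible component.

\begin{theorem}\label{thm:curve}
The zero set of $\Delta$ in $\cX$ has finitely many algebraic components.
If a non-algebraic component is invariant under complex conjugation, then
it has multiplicity one and is the only non-algebraic component.
\end{theorem}

\begin{proof}
We fix a small $p_0>0$ and consider the generator
$\kappa_i=-\ii\omega(v_i^{-2}-p_0^2)^{1/2}$, $\omega\in\C$. We claim that
all but finitely many of its zeros with $\Re\omega\ge0$ lie on one
component, and that $\rmd\Delta\ne0$ at these zeros.

On this generator $\Theta=|\Im(\theta_P+\theta_S)|$. If $|\omega|$ is
large and $|\Im\omega|\ge C\log|\omega|$ with $C$ large, then the first
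or the last term of $F_p$ dominates \eqref{wkb}. Hence the large zeros
satisfy $|\Im\omega|\le C\log|\omega|$.

The Jacobian of $(\theta_P,\theta_S)$ with respect to $(\omega,k)$ is
$T_PT_S'-T_ST_P'$. It is nonzero at $p_0$, because
$-T'/T=p\int\eta^{-1}\big/\int\eta$ and $\eta_P<\eta_S$. Therefore
\[
\vartheta=(\theta_P,\theta_S)+\tfrac{\ii n}{2}(\log\omega)(1,1)
\]
is a holomorphic coordinate far out in a conic neighborhood of the ray
$k=p_0\omega$, $\omega>0$. We have
$(X,Y)=(e^{\ii\vartheta_1},e^{\ii\vartheta_2})$. Let $\Omega_C$ be the
set of large $\vartheta$ within distance $C\log|\vartheta|$ of the ray
through $(T_P(p_0),T_S(p_0))$. For some $C$, it contains all but finitely
many of the zeros in question.

On any $\Omega_C$ we have $k/\omega\to p_0$ and
$\Theta=\mathcal O(\log|\omega|)$. So, up to a nonvanishing factor,
\[
\Delta=F_{p_0}(X,Y)+o(1)(1+|X|^2)(1+|Y|^2),\qquad|\vartheta|\to\infty .
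\]
By Cauchy's estimates, the same holds for the derivatives in $\vartheta$.
We apply \eqref{lower} and the implicit function theorem. Far out in
$\Omega_C$, the zero set of $\Delta$ is a normal graph over $\mathcal V$
whose height tends to zero, and $\rmd\Delta\ne0$ on it.

It now suffices to join any two distant points of
$\mathcal V\cap\Omega_C$ by a distant path in
$\mathcal V\cap\Omega_{C'}$, for a fixed $C'$. The quotient of
$\mathcal V$ by $(2\pi\mathbb Z)^2$ is a compact curve with finitely many
punctures. At each puncture, one of $X^{\pm1},Y^{\pm1}$ is a local
coordinate. Moving radially in it brings any point into a fixed strip
$|\Im\vartheta|\le C_0$. On the way, $\Re\vartheta$ changes by a bounded
amount and $|\Im\vartheta|$ increases by at most a bounded amount. Since
$\mathcal V$ is connected and periodic, two points of $\mathcal V$ in the
strip can be joined in $\mathcal V$ within a bounded distance of the
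segment between them. This proves the claim.

There are countably many components, so one of them, $G$, serves for
uncountably many $p_0$. It has multiplicity one. Conjugation acts on our
generators by $\omega\mapsto-\bar\omega$, so $\overline G$ accounts for
the large zeros with $\Re\omega\le0$. The union of the other components
meets uncountably many generators in finite sets. It is algebraic by
Lemma~\ref{lem:alg}. Finally, a non-algebraic component that is invariant
under conjugation must equal both $G$ and $\overline G$.
\end{proof}

\section{Recovery of a smooth medium from \textit{P}-wave reflections}
\label{sec:4}

The next statement belongs to the classical theory of one-dimensional
inverse problems in the time domain; see, for example, Romanov \cite{Ro}.
We prove the version that we need.

\begin{proposition}\label{prop:refl}
Let $m$ and $\tilde m$ be $C^\infty$ media on $(-\infty,h]$ and
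$(-\infty,\tilde h]$, with free surfaces at $h$ and $\tilde h$. Suppose
that they equal the same constant below $Z_I$. If
$\sS_{11}=\tilde\sS_{11}$, then $h=\tilde h$ and $m=\tilde m$.
\end{proposition}

\begin{proof}
We fix a small $p\ge0$, put $\omega=\ii s$ and $k=p\omega$, and divide
$\tau$ by $s$. Then \eqref{sys} is the Laplace transform of a system
$\partial_Zy=A(Z)\partial_ty$. This is the elastic wave equation for
fields that depend on $(t-px_1,Z)$. It is strictly hyperbolic, with
slownesses $\pm\eta_P$ and $\pm\eta_S$, and the free surface conserves
its energy.

Let $T(Z)=\int_{Z_I}^Z\eta_P$. Let $y(Z,t)$ be the solution generated by
an upgoing \textit{P} wave in the half space whose profile is a step
function. It vanishes for $t<T(Z)$. Until the front reaches the surface,
$y$ is smooth on $t\ge T(Z)$, and its value on the front is a nonzero
multiple of the local upgoing \textit{P} eigenvector
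\cite[Chapters~V and VI]{CH}. We define $\tilde T$ and $\tilde y$ in the
same way, and set
\[
\mathcal B(Z,t)=\int[y(Z,t'),\tilde y(Z,t-t')]\,\rmd t' .
\]
In the half space, the Laplace transform of $\mathcal B$ is a multiple of
$\tilde\sS_{11}-\sS_{11}$, so $\mathcal B=0$ there. Also $\mathcal B=0$
for $t<T(Z)+\tilde T(Z)$.

Suppose that the media agree below some $Z_*<\min(h,\tilde h)$. We
integrate \eqref{rec} in $Z$. For $t$ slightly larger than $2T(Z_*)$, we
obtain
\[
\int_{Z\ge Z_*}\big(t-T(Z)-\tilde T(Z)\big)_+\,
\mathcal K(Z,t)\cdot(\tilde m-m)(Z)\,\rmd Z=0,
\]
with a smooth vector $\mathcal K$. On $t=T+\tilde T$, evaluating $\cE$ on
the two eigenvectors shows that $\mathcal K$ is a nonzero multiple of
\[
\mathbf k(Z,p)=\big(c_P^{-2}\tilde c_P^{-2},\ 2q^2,\ q\big),\qquad
q=\eta_P\tilde\eta_P-p^2 .
\]
Differentiating twice in $t$ gives, for $Z$ slightly above $Z_*$,
\[
|\mathbf k(Z,p)\cdot(\tilde m-m)(Z)|\le C\int_{Z_*}^Z|\tilde m-m| .
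\]
Since $q$ is strictly decreasing in $p$, three values of $p$ give three
independent vectors $\mathbf k$. By Gronwall's inequality, the media
agree beyond $Z_*$. Hence they agree up to $\min(h,\tilde h)$.

Suppose that $h<\tilde h$, and take $p=0$. The reflected \textit{P} wave
of $m$ at $Z_I$ then jumps at time $2T(h)$, while that of $\tilde m$ is
smooth at that time. This contradicts $\sS_{11}=\tilde\sS_{11}$.
\end{proof}

\section{A smooth layer over a half space}\label{sec:5}

\begin{theorem}\label{thm:layer}
Let $m$ and $\tilde m$ satisfy Assumption~\ref{ass:jump}. Their layers
may have different thicknesses and their half spaces may differ. If
$\mathcal D(m)\cap\mathcal D(\tilde m)$ contains a non-algebraic arc,
then $\tilde m$ is a constant multiple of $m$.
\end{theorem}

The proof occupies Sections~\ref{sec:51}--\ref{sec:54}.
Theorem~\ref{thm:curve} determines $\Delta$ only up to a rational factor,
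and most of the work consists in removing this factor.

\subsection{The reflection matrix at imaginary frequency}\label{sec:51}

We take $k=\zeta k_0$ and $\omega^2=-\zeta^2$, with $k_0$ real and
$\zeta\to+\infty$. We choose the signs $a,b>0>a_1,b_1$. Let $\cN^0$ be
the span of $e_{P,1}(a_1)$ and $e_{S,1}(b_1)$, and let $\sS^0$ be defined
like $\sS$ with $\cN^0$ in place of $\cN$. Then \eqref{SDelta} holds for
$\sS^0$ with $\Sigma(a_1,b_1;\cdot,\cdot)$ in place of $\Delta$. By
\eqref{brackets},
\begin{equation}\label{S21}
\sS^0_{21}=-\frac{2a(UW-a_1b_1MV)}{\Sigma(a_1,b_1;a,b)}\not\equiv0 .
\end{equation}
At $k=0$ the matrix $\sS^0$ is diagonal, with entries
\begin{equation}\label{normal}
-\frac{\rho_Ic_{P,I}-\rho_1c_{P,1}}{\rho_Ic_{P,I}+\rho_1c_{P,1}},\quad
-\frac{\rho_Ic_{S,I}-\rho_1c_{S,1}}{\rho_Ic_{S,I}+\rho_1c_{S,1}}
\quad\in(-1,0).
\end{equation}
In terms of the impedance matrices of the two homogeneous half spaces,
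\begin{equation}\label{imped}
\Sigma(a_1,b_1;a,b)=(k^2-a_1b_1)(k^2-ab)\det(\mathcal Z_1+\mathcal Z_I).
\end{equation}
These matrices are positive definite for $\omega^2\le0$; see
\cite[Section~4]{dHINZ}. So $\Sigma\ne0$ for $\omega^2<0$, and for
$k\ne0$ it vanishes exactly like $\omega^4$ at $\omega=0$.

We regard a $2\times2$ matrix $\dot\sS$ as the endomorphism of $\C^4$
that vanishes on $e_P(a)$, $e_S(b)$ and maps $e_P(-a)$, $e_S(-b)$ into
their span by the matrix $\dot\sS$.

\begin{lemma}\label{lem:ell}
As $\zeta\to+\infty$, we have $\sS\to\sS^0$. Suppose that $m_I=\tilde m_I$
and that the derivatives of $m$ and $\tilde m$ of order less than
$j\ge1$ agree at the feet of their layers. Let $\dot m$ be the $j$th
derivative of $\tilde m$ there, minus that of $m$. Then
$\tilde\sS-\sS=\dot\sS+o(\zeta^{-j})$, where $\dot\sS$ is homogeneous of
degree $-j$ and
\begin{equation}\label{Sdot}
(-1)^j[e,\dot\sS e']=\frac{\gamma}{(\nu+\nu')^{j+1}} .
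\end{equation}
Here $e,e'\in\{e_{P,1}(a_1),e_{S,1}(b_1)\}$ have exponents $\nu,\nu'$,
and $\gamma$ is the corresponding expression \eqref{gamma} for the medium
$m_1$.
\end{lemma}

\begin{proof}
For real $u$ we have $\cE_m(u,u)\ge c(|u'|^2+\zeta^2|u|^2)$. So there is
exactly one traction-free solution with given $u(Z_I)$. The energy
estimate with an exponential weight gives, for small $\varepsilon>0$,
\[
\int_{Z_I}^0e^{2\varepsilon\zeta(Z-Z_I)}\big(|u'|^2+\zeta^2|u|^2\big)\rmd Z
\le C\zeta|u(Z_I)|^2 .
\]
In the variable $\zeta(Z-Z_I)$, the solution therefore converges to the
decaying solution of the medium $m_1$. Thus $\sS\to\sS^0$.

We align the feet of the two layers. Take $y,y'\in\cN$ and
$\tilde y'\in\tilde\cN$ with the same components along $e_P(-a)$ and
$e_S(-b)$ as $e$, $e'$ and $e'$, respectively. Then
$[y,\tilde y']=[y,\tilde y'-y']=[e,(\tilde\sS-\sS)e']$. By \eqref{rec}
and the weighted estimate, the leading term of this bracket is
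\[
-\gamma\int_0^\infty\frac{z^j}{j!}e^{(\nu+\nu')z}\,\rmd z
=\frac{(-1)^j\gamma}{(\nu+\nu')^{j+1}} .\qedhere
\]
\end{proof}

\subsection{The two sides of the interface}

Let $v_1,\dots,v_L$ be the distinct numbers among the wave speeds of the
two half spaces. The common arc lifts to a real arc in $\cX$ with all
$\kappa_i>0$. This arc lies in an irreducible curve $G$, which is a
component for both $\Delta$ and $\tilde\Delta$. The curve $G$ is not
algebraic and is invariant under conjugation. By
Theorem~\ref{thm:curve}, each of the two divisors is $G$ plus an
algebraic divisor.

Suppose that $\tilde c_{P,I}\notin\{c_{P,I},c_{S,I}\}$. Changing the sign
of the corresponding coordinate preserves $\Delta$, and hence $G$. By
\eqref{SDelta}, $\tilde\sS_{11}$ then has finitely many zeros and poles
on a generic generator. On a generic generator of Section~\ref{sec:51},
it is therefore a rational function of $\zeta$ times an exponential. It
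has a finite nonzero limit as $\zeta\to+\infty$. So it is rational, and
it has the same limit as $\zeta\to-\infty$. But \eqref{SDelta} gives
$\tilde\sS_{11}(-\zeta)=\tilde\sS_{22}(\zeta)/\det\tilde\sS(\zeta)$.
Hence $\tilde\sS^0_{11}\det\tilde\sS^0=\tilde\sS^0_{22}$. At $k=0$ this
says that $(\tilde\sS^0_{11})^2=1$, contrary to \eqref{normal}. The same
argument applies to $\tilde c_{S,I}$.

Thus the half spaces have the same speeds, and $\cX=\C^2$. We multiply
$\tilde m$ by a constant so that $\tilde m_I=m_I$. Both determinants are
of exponential type, so
\[
\phi=\tilde\Delta/\Delta
\]
is a rational function times $e^{h_1a+h_2b}$. The quotients
$\tilde\sS_{ii}/\sS_{ii}$ have finite nonzero limits on generic rays, by
Lemma~\ref{lem:ell}. Hence $h_1=h_2=0$, and $\phi$ is rational.

It follows that $\phi(-a,-b)/\phi(a,b)\to\pm1$ on generic rays. So
$\det\tilde\sS^0=\pm\det\sS^0$, and the sign is $+$ by \eqref{normal}.
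Changing the sign of $a_1$ or of $b_1$ inverts one of the numbers
\eqref{normal}. Thus the algebraic function $\det\sS^0$ is branched at
the phase velocities $c_{P,1}$ and $c_{S,1}$. These differ from the
speeds of the half space, so they must be $\tilde c_{P,1}$ and
$\tilde c_{S,1}$. The product of the numbers \eqref{normal} is strictly
decreasing in $\rho_1$. We conclude that $\tilde m_1=m_1$.

\subsection{Derivatives at the interface}

\begin{lemma}\label{lem:jets}
All derivatives of $m$ and $\tilde m$ agree at the feet of their layers.
\end{lemma}

\begin{proof}
Let $j$ and $\dot m$ be as in Lemma~\ref{lem:ell}. We show that
$\dot m=0$. By \eqref{SDelta} and that lemma, we have expansions at
infinity
\[
\frac{\phi(-a,b)}{\phi(a,b)}=1+\hat\alpha+\cdots,\quad
\frac{\phi(a,-b)}{\phi(a,b)}=1+\hat\beta+\cdots,\quad
\frac{\phi(-a,-b)}{\phi(a,b)}=1+\hat\alpha+\hat\beta-\psi+\cdots .
\]
Here $\hat\alpha,\hat\beta,\psi$ are rational in $(a,b)$ and homogeneous
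of degree $-j$. Since $\sS_{12}\sS_{21}=\sS_{11}\sS_{22}-\det\sS$,
\[
\dot\sS_{11}=\hat\alpha\sS^0_{11},\qquad
\dot\sS_{22}=\hat\beta\sS^0_{22},\qquad
\dot\sS_{12}=\frac{\hat\alpha+\hat\beta}2\sS^0_{12}
+\frac{\psi\det\sS^0}{2\sS^0_{21}} .
\]
We put $\alpha=(-1)^{j+1}\hat\alpha/(2a\rho_I\omega^2)$ and
$\beta=(-1)^{j+1}\hat\beta/(2b\rho_I\omega^2)$. For $y\in\cN^0$, we find
\begin{multline}\label{form}
(-1)^j[y,\dot\sS y]=\alpha[y,e_P(a)][y,e_P(-a)]+\beta[y,e_S(b)][y,e_S(-b)]\\
+\frac{(-1)^j\psi}{2b\rho_I\omega^2}\,\frac{\det\sS^0}{\sS^0_{21}}\,
[y,e_P(a)][y,e_S(b)] .
\end{multline}

\medskip\noindent\textbf{Vanishing of $\psi$.}
We take $y=e_{P,1}(a_1)$. By \eqref{Sdot}, $b_1$ then enters \eqref{form}
only through $\det\sS^0/\sS^0_{21}$. If $\psi\not\equiv0$, it follows
from \eqref{S21} that
\[
\frac{k\,\Sigma(a_1,b_1;-a,-b)}{UW-a_1b_1MV}
\]
is even in $b_1$. At $k=0$, this fractional linear function of $b_1$
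becomes
\[
\frac{(a_1V-aU)(b_1V-bU)}{d_1+d_2a_1b_1},\qquad
d_1=\rho_1(\rho_1-\rho_I)\omega^4,\quad d_2=2(\mu_I-\mu_1)\rho_I\omega^2 .
\]
Evenness requires $d_1V+d_2a_1bU=0$ at $k=0$, for both signs of $a_1$.
This is impossible, so $\psi=0$.

By definition, $\hat\alpha$ is odd in $a$ and $\hat\beta$ is odd in $b$.
Changing the two signs one after the other, in either order, shows that
\[
\hat\alpha(a,b)+\hat\beta(a,b)=\hat\alpha(a,b)+\hat\beta(-a,b)
=\hat\alpha(a,-b)+\hat\beta(a,b).
\]
Hence $\alpha$ and $\beta$ are rational functions of $(k^2,\omega^2)$.
They are homogeneous of degree $-j-3$ in $(k,\omega)$. We show that they
vanish. This is clear if $j$ is even, so let $j$ be odd.

\medskip\noindent\textbf{Equations for $\alpha$ and $\beta$.}
We set
\begin{gather*}
\Pi_1=a_1^2V^2-a^2U^2,\qquad \Pi_2=b_1^2V^2-b^2U^2,\\
\Pi_3=W^2-a^2b_1^2M^2,\qquad \Pi_4=W^2-a_1^2b^2M^2,\qquad
\Pi=V^2W^2-a^2b^2U^2M^2,
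\end{gather*}
and
\[
t_1=\Pi_1\alpha+\Pi_4\beta,\quad t_2=\Pi_3\alpha+\Pi_2\beta,\quad
t_3=VW\alpha-b^2UM\beta,\quad t_4=VW\beta-a^2UM\alpha .
\]
We polarize \eqref{form} and use \eqref{brackets} and \eqref{Sdot}. This
gives
\begin{equation}\label{t}
t_1=\frac{\gamma_{PP}}{(2a_1)^{j+1}},\qquad
t_2=\frac{\gamma_{SS}}{(2b_1)^{j+1}},\qquad
a_1t_3+b_1t_4=\frac{\gamma_{PS}}{(a_1+b_1)^{j+1}} .
\end{equation}
The last identity holds for both signs of $b_1$. We examine poles along
lines through the origin of the $(k^2,\omega^2)$-plane. By \eqref{t},
$t_1$ can have a pole only on $a_1=0$, and $t_2$ only on $b_1=0$. The
functions $t_3$ and $t_4$ can have poles only on $\omega=0$.

Using $K=WM-UV$, one checks that
\begin{align}
K\Pi_4\beta&=WMt_1-a_1^2VMt_3-UWt_4,\label{s1}\\
K\Pi_2\beta&=-UVt_2+UWt_3+b_1^2VMt_4,\label{s2}\\
\Pi\beta&=a^2UMt_3+VWt_4,\label{s3}\\
b_1^2\Pi-W^2\Pi_2-b^2U^2\Pi_4&=b^2U^2M^2\omega^2\ell .\label{s4}
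\end{align}
Here $\ell=(a_1^2b^2-a^2b_1^2)/\omega^2$ is a nonzero linear form in
$(k^2,\omega^2)$. Each identity has a mirror image, obtained by
exchanging $(\alpha,a,a_1,t_1,t_3,\Pi_1,\Pi_3)$ with
$(\beta,b,b_1,t_2,t_4,\Pi_2,\Pi_4)$ and replacing $\ell$ by $-\ell$.

\medskip\noindent\textbf{Location of the poles.}
There are five cases.

(a) On $k=0$, we have $\Pi_3=\Pi_4=0$ and $\Pi_1\Pi_2\ne0$. So $\alpha$
and $\beta$ are regular.

(b) On $a_1=0$, take $k=1$. Then $a^2>0>b_1^2$, so $\Pi_3>0$. By the
mirror image of \eqref{s1}, $\alpha$ is regular. We have $b^2UM\ne0$,
because $c_{P,1}\ne c_{S,I}$. The regularity of $t_3$ now gives that of
$\beta$.

(c) On $b_1=0$, take $k=1$. Then $\rho_1\omega^2=\mu_1$ and
$\rho_I\omega^2<\mu_I$. Hence $U-V>0$ and $U+V>3(\mu_I-\mu_1)>0$. As
$a^2>a_1^2>0$, we get $\Pi_1<0$. By the mirror image of \eqref{s2},
$\alpha$ is regular. So is $\beta$, as in (b).

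(d) On $\omega=0$, take $a=b=k$ and $a_1=b_1=-k$. The four brackets
\eqref{brackets} are $\mathcal O(\omega^2)$. With $(-a,-b)$ in place of
$(a,b)$, the diagonal ones tend to $-2k^2M$ and the others to $2k^2M$.
Thus every $\Pi_i$ is divisible by $\omega^2$, and
\[
\Pi_1\Pi_2-\Pi_3\Pi_4=4k^4M^2\,\Sigma(a_1,b_1;a,b)+\mathcal O(\omega^6).
\]
By \eqref{imped} and the regularity of $t_1$ and $t_2$, the functions
$\omega^2\alpha$ and $\omega^2\beta$ are regular.

(e) On any other line, $\Pi_4\beta$, $\Pi_2\beta$ and $\Pi\beta$ are
regular by \eqref{s1}--\eqref{s3}. If $bU\ne0$, then $\ell\beta$ is
regular by \eqref{s4}. If $U=0$, then $\Pi_2\ne0$. If $b=0$, then
$\Pi_2=b_1^2V^2$ and $\Pi_4=W^2$ do not both vanish, since
$W-kV=k\rho_1\omega^2$. So $\ell\beta$ is regular in all cases. By
symmetry, $\ell\alpha$ is regular.

\medskip\noindent\textbf{Vanishing of $\alpha$ and $\beta$.}
We have shown that $\omega^2\ell\alpha$ and $\omega^2\ell\beta$ have no
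poles. They are homogeneous of degree $1-j$, so they vanish if $j>1$. For
$j=1$ they are constants, $A$ and $B$. In that case, \eqref{t} and
\eqref{gamma} give
\[
t_3=k\,\frac{2\dot\mu(k^2-b_1^2)-\dot\rho\,\omega^2}{a_1^2-b_1^2},
\]
which is a constant multiple of $k$. On $\omega=0$ we have
$VW=b^2UM\ne0$. Hence $A=B$.

Suppose that $A\ne0$. Then the line $\ell=0$ belongs to case (e). The
regularity of $t_3$ and $t_4$ gives $VW=b^2UM=a^2UM$ on this line. Since
$a^2\ne b^2$ there, $U=0$ and $VW=0$. But $U=0$ implies
$V=-(\rho_1+\rho_I)\omega^2\ne0$ and $W=-k\rho_I\omega^2\ne0$. This is a
contradiction.

Thus $\alpha=\beta=0$ for every $j$. By \eqref{form} and \eqref{Sdot},
$\gamma_{PP}\equiv0$. By \eqref{gamma}, $\dot m=0$.
\end{proof}

\subsection{End of the proof}\label{sec:54}

By Lemmas~\ref{lem:ell} and \ref{lem:jets},
$\tilde\sS-\sS=\mathcal O(\zeta^{-\infty})$. The quotients
$\tilde\sS_{11}/\sS_{11}$, $\tilde\sS_{22}/\sS_{22}$ and
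$\det\tilde\sS/\det\sS$ are rational, so they equal $1$. Then
$\tilde\sS_{21}=\pm\sS_{21}$, and the sign is $+$ by \eqref{S21}. Hence
$\tilde\cN=\cN$ for all $(k,\omega)$.

We align the feet of the two layers. By Lemma~\ref{lem:jets}, the layers
have a common $C^\infty$ continuation downward that is eventually
constant. The two continued media have the same reflection matrix,
because $\tilde\cN=\cN$. By Proposition~\ref{prop:refl}, the layers
coincide. This proves Theorem~\ref{thm:layer}.\qed

\subsection{Non-algebraic branches}

\begin{corollary}
Under Assumption~\ref{ass:jump}, all algebraic arcs in $\mathcal D(m)$
lie on one algebraic curve, and $\mathcal D(m)$ contains non-algebraic
arcs. In particular, if $\tilde m$ also satisfies the assumption and
$\mathcal D(\tilde m)=\mathcal D(m)$, then $\tilde m$ is a constant
multiple of $m$.
\end{corollary}

\begin{proof}
The first statement follows from Theorem~\ref{thm:curve}. It implies
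that, for large $k$, only a bounded number of eigenvalues lie on
algebraic arcs. On the other hand, the number of eigenvalues below
$c_{S,I}^2k^2$ tends to infinity with $k$. This follows from the min-max
principle, applied to fields $u=(\chi'/k,\chi)$ with disjoint supports in
the region where $c_S<c_{S,I}$. The eigenvalues have multiplicity at most
two, and they lie on arcs by analytic perturbation theory
\cite[Chapter~VII]{Ka}.
\end{proof}

The branch of greatest practical interest is the subsonic one, studied in
\cite[Section~4]{dHINZ}. Let $c_R$ be the Rayleigh speed of the
homogeneous medium $m_0$. The first hypothesis below holds whenever $c_S$
is smallest at the surface.

\begin{proposition}
Let $m$ satisfy Assumption~\ref{ass:jump}. Suppose that $c_R<\min c_S$
and that $c_R$ is not the speed of a Stoneley wave between $m_1$ and
$m_I$. Then, for large $k$, there is exactly one branch with
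$\omega/k\to c_R$, and it is not algebraic.
\end{proposition}

\begin{proof}
For $c=\omega/k$ near $c_R$, the four exponents are distinct, and the
proof of Lemma~\ref{lem:wkb} applies. Now $X=e^{-kL_P(c)}$, with
$L_P=\int_{Z_I}^0(1-c^2/c_P^2)^{1/2}\rmd Z$, and likewise for $Y$. The
matrix $r$ is regular by hypothesis, and $\det R=1$. Let $\cR_0(c)$ be
$\cR(a_0,b_0)$ at $k=1$. It has a simple zero at $c_R$. The matrix
$\hat R=\cR_0R$ is regular. At $c_R$ it has nonzero diagonal entries and
zero determinant, so all its entries are nonzero. As long as $X$, $Y$ and
$XYe^\Theta$ are bounded, the equation $\Delta=0$ reads
\begin{equation}\label{sub}
\cR_0(c)\big(1+X^2Y^2\det r\big)-\operatorname{trace}(\sT\hat R\sT r)
=\mathcal O(1/k).
\end{equation}
For $k\to+\infty$, Rouch\'e's theorem gives exactly one solution near
$c_R$. It is real, and $c(k)=c_R+\mathcal O(1/k)$.

Suppose that $c(k)$ is algebraic. Its Puiseux series then continues it to
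$k\to\ii\infty$, with $c=c_R+c'/k+o(1/k)$. There $\Theta$ is bounded, so
the trace in \eqref{sub} tends to zero. Up to $o(1)$, this trace is a
trigonometric polynomial in $|k|$ with the distinct frequencies $2L_P$,
$L_P+L_S$ and $2L_S$. Hence $r=0$ at $c_R$.

This means that the solutions decaying downward span the same plane for
$m_1$ and for $m_I$. On such a plane, the vector $ke_P-ae_S$ has $u_3=0$
and
\[
\tau_1/u_1=\rho\omega^2a/(k^2-ab).
\]
By Assumption~\ref{ass:jump}, this number is strictly larger for $m_I$
than for $m_1$. This is a contradiction.
\end{proof}

\section{Globally smooth media}\label{sec:6}

We fix $Z_I<0$. Let $\mathcal M$ be the set of media that are $C^\infty$
on $(-\infty,0]$ and constant below $Z_I$, with the $C^\infty$ topology.
It is an open subset of a Fr\'echet space.

\begin{theorem}\label{thm:smooth}
There is a dense $G_\delta$ set $\mathcal G\subset\mathcal M$ with the
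following property. If $m,\tilde m\in\mathcal G$ and
$\mathcal D(m)\cap\mathcal D(\tilde m)$ contains an arc, then $\tilde m$
is a constant multiple of $m$. The same holds in the subclass
$\rho\equiv1$.
\end{theorem}

We write $D=\Delta/(a-b)$ and show that its zero set is generically
irreducible. By \eqref{origin}, the lowest homogeneous part of $D$ is a
cubic form. So at most three lines through the origin can be components.
The line $a=b$ is not among them, and neither is $a=-b$. The line $a=0$
is not among them if $\lambda_I\ne0$.

We fix a closed ball $B\subset\C^2$ centered at the origin. We call an
irreducible curve \emph{pure} if $\tau^P$ or $\tau^S$ vanishes on it. If
$\lambda_I\ne0$, no line through the origin is pure, as the leading terms
$(2\mu ka,g)$ and $(g,2\mu kb)$ show. In the next two lemmas,
$m\in\mathcal M$ is constant below some $Z_1>Z_I$, $\lambda_I\ne0$, and
$J\subset(Z_I,Z_1)$ is an open interval.

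We perturb $m$ to $m+tf$, with $f$ supported in $J$, and denote the
derivative at $t=0$ by a dot. If $y$ is a traction-free solution for $m$,
then \eqref{rec} gives
\begin{equation}\label{var}
u(0)\cdot\dot\tau^P=\int_J\cE_f(u,u^P)\,\rmd Z,
\end{equation}
and likewise for $S$.

\begin{lemma}\label{lem:pure}
There is $f=(0,\chi,0)$, with $\chi\in C_0^\infty(J)$, such that $m+tf$
has no pure curve meeting $B$ for all small $t\ne0$.
\end{lemma}

\begin{proof}
Finitely many pure curves of $m$ meet $B$. Let $C$ be one of them, say
with $\tau^P=0$ on $C$. Near a generic point $x_0\in C$, we write
$\tau^P=\varpi^lv$, where $\varpi$ is a local equation of $C$ and
$v(x_0)\ne0$. At $x_0$, let $y\neq0$ be a traction-free solution with
$u(0)\cdot v(x_0)=0$. On $J$, it is a combination of the four plane
waves. The values of $\cE_{(0,1,0)}$ on pairs of plane waves are given by
\eqref{gamma}, with all choices of signs, together with $2(k^2-a^2)^2$
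and $(k^2-b^2)^2$. They are nonzero at $x_0$, and the four exponents are
distinct, because $C$ is not a line through the origin. So \eqref{var} is
a nonzero linear functional of $\chi$. We choose $\chi$ so that these
finitely many functionals, for $P$ and for $S$, are all nonzero.

Suppose that $m+t_if$ has a pure curve meeting $B$ for a sequence
$t_i\to0$, $t_i\ne0$. By (A1) of the appendix, a subsequence of these
curves accumulates on one of the curves $C$, of the same type. So there
are points tending to $x_0$ at which
\[
\varpi^l\big(v(x_0)+o(1)\big)+t_i\big(\dot\tau^P(x_0)+o(1)\big)=0 .
\]
Then $\varpi^l=\mathcal O(t_i)$. Pairing with $u(0)$ gives
$u(0)\cdot\dot\tau^P(x_0)=0$, contrary to the choice of $\chi$.
\end{proof}

\begin{lemma}\label{lem:trans}
Suppose that no pure curve of $m$ meets $B$, and let $n\ge1$. Then there
are $z\in J$ and $f$ supported in $J$ with the following properties. For
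small $t\ne0$, $m+tf$ satisfies Assumption~\ref{ass:n} with $z$ in place
of $Z_I$. For all but countably many small $t$, no algebraic component of
the zero set of $D$ for $m+tf$ meets $B$.
\end{lemma}

\begin{proof}
Let $\chi(Z)$ be $Z_+^n$ times a cutoff function that equals $1$ near $0$
and has small support. We put
\[
f_z=(\dot\lambda,1,0)\,\chi(\cdot-z),
\]
with $z$ in a subinterval of $J$. We choose $\dot\lambda<-2$ such that
$\gamma_{PP}$ does not vanish on any of the three lines mentioned above.
Then Assumption~\ref{ass:n} holds.

Let $C$ be a component for $m$ that meets $B$, and let $l$ be its
multiplicity. Since $C$ is not pure, at a generic point of $C$ the
traction-free combinations of $y^P$ and $y^S$ are the multiples of one
solution $y=v_1y^P+v_2y^S$, with $v_1v_2\ne0$. As
$[y,y^P]=[y,y^S]=0$, the vector $u(0)$ spans the left kernel of
$(\tau^P,\tau^S)$. By \eqref{var}, $\dot D$ is a nonzero multiple of
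$\int\cE_{f_z}(u,u)$, with a factor that does not depend on $z$. Thus, on
$C$,
\begin{equation}\label{Ddot}
\dot D=\alpha_1e^{2az}+\alpha_2e^{(a+b)z}+\alpha_3e^{2bz} .
\end{equation}
Here $\alpha_1$ and $\alpha_3$ are generically nonzero multiples of
$\gamma_{PP}\int\chi e^{2aZ}\rmd Z$ and $\gamma_{SS}\int\chi e^{2bZ}\rmd Z$.
If $a$ is not constant on $C$, then $\alpha_1\not\equiv0$. Otherwise, $C$
is a line $a=\text{const}\ne0$, and $\alpha_3\not\equiv0$. We treat the
first case; in the second, the roles of $a$ and $b$ are exchanged. We
discard the countably many $z$ for which \eqref{Ddot} vanishes
identically on one of the curves $C$.

We fix $z$, and a generic point of each $C$ at which $\dot D\ne0$. Near
this point, we solve the equation $D=0$ for $t$ and take an $l$th root.
The zero set for $m+tf_z$ then consists of the graphs $b=\varphi(a,s)$
with $s^l=t$. The function $\varphi$ is holomorphic, and
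\[
\big(\partial_s\varphi(a,0)\big)^l=H_z:=-\,l!\,\dot D/\partial_b^lD
\qquad\text{on }C .
\]
By (A1), for small $t$, every component that meets $B$ contains one of
these graphs.

Suppose that the conclusion fails for this $z$. Then, for some $C$, the
function $\varphi(\cdot,s)$ is algebraic for uncountably many $s$. By
(A2), $C$ is algebraic and $H_z$ is an algebraic function of $a$.

Suppose that this happens for every $z$. Then one $C$ serves for
uncountably many $z$. The function $H_z$ is entire in $z$. By (A2) again,
$H_z$, $\partial_zH_z$ and $\partial_z^2H_z$ are algebraic for all
$z\in\C$. The exponents in \eqref{Ddot} are distinct algebraic functions
on $C$. Inverting their Vandermonde matrix, we find that
$\alpha_1e^{2az}/\partial_b^lD$ is algebraic for every $z$. Hence
$e^{2a}$ is an algebraic function of $a$, which is false.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
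We say that a medium \emph{splits over} $B$ if the divisor of $D$ is a
sum of two effective divisors that both meet $B$. By (A1), this property
passes to uniform limits of media. So the media in $\mathcal M$ that
split over $B$ form a closed set. We show that it is nowhere dense.

Let $m\in\mathcal M$ and $n\ge1$. Since $m-m_I$ vanishes to infinite
order at $Z_I$, a small perturbation makes $m$ constant below some
$Z_1>Z_I$, with $\lambda_I\ne0$. We apply Lemma~\ref{lem:pure} in the
upper half of $(Z_I,Z_1)$, and then Lemma~\ref{lem:trans} in the lower
half. We obtain a medium $m'$, arbitrarily close to $m$ in $C^{n-1}$,
which satisfies Assumption~\ref{ass:n}. No algebraic component of its
function $D$ meets $B$.

This function vanishes to order three at the origin. Since three is odd,
one of the components through the origin is invariant under conjugation.
By Theorem~\ref{thm:curve}, it has multiplicity one and is the only
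component that meets $B$. So $m'$ does not split over $B$. Mollifying it
near $z$ gives media in $\mathcal M$ that converge to $m'$ in $C^{n-1}$.
Eventually these do not split over $B$ either. As $n$ is arbitrary, the
closed set is nowhere dense.

We let $\mathcal G$ consist of the media that split over no ball of
integer radius, and for which Rayleigh's cubic
\[
\xi^3-8\xi^2+8(3-2\eta)\xi-16(1-\eta),\qquad \eta=c_{S,I}^2/c_{P,I}^2,
\]
has distinct roots. The last condition excludes finitely many $\eta$. By
Baire's theorem, $\mathcal G$ is a dense $G_\delta$ set. For
$m\in\mathcal G$, the divisor of $D$ is one irreducible curve with
multiplicity one.

Let $m,\tilde m\in\mathcal G$ share an arc. The images of their curves in
the $(k^2,\omega^2)$-plane are irreducible analytic curves with a common
arc, so they coincide. By \eqref{origin}, the tangent lines of the image
at the origin are $\omega^2=\xi c_{S,I}^2k^2$, where $\xi$ runs through
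the roots of the cubic. The sum of the three slopes is $8c_{S,I}^2$, and
their product is $16(1-\eta)c_{S,I}^6$. Hence the half spaces have the
same speeds, and we may assume that $\tilde m_I=m_I$.

Now $D$ and $\tilde D$ have the same divisor in the same plane. So
$\tilde\Delta$ is a constant multiple of $e^{h_1a+h_2b}\Delta$, with
$h_1,h_2$ real, and $\tilde\sS_{11}=e^{-2h_1a}\sS_{11}$. We refer both
reflection coefficients to a sufficiently deep level. A vertical
translation of $\tilde m$ then removes the exponential. By
Proposition~\ref{prop:refl}, the translated medium coincides with $m$,
including the position of its surface. So the translation is trivial, and
$\tilde m=m$.

If $\rho\equiv1$, then none of the perturbations above changes $\rho$.
This proves the last statement.
\end{proof}

\section{Love waves}\label{sec:7}

Love waves solve $(\mu u')'=(\mu k^2-\rho\omega^2)u$ with $u'(0)=0$. For
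them, algebraic branches do occur, and such a branch need not determine
even the wave speed.

\begin{proposition}
Fix $\beta>0$. Let $h$ be any smooth function on $(-\infty,0]$ with $h=1$
below $Z_I$, $0<h\le1$ for $Z<0$, $h(0)=0$ and $h'(0)=-\beta$. Define
$\mu$ and $\rho$ by
\[
\frac{\mu'}{\mu}=-\frac{h'+\beta(1-h^2)}{h},\qquad \mu(Z_I)=1,\qquad
\rho=\mu(2-h^2).
\]
These are smooth positive functions, equal to $1$ below $Z_I$, and
$c_S^2=1/(2-h^2)$. The fundamental Love dispersion curve is
\[
k^2=2b^2+\beta b,\qquad \omega^2=b^2+\beta b,\qquad b>0,
\]
for every choice of $h$.
\end{proposition}

\begin{proof}
The numerator of $\mu'/\mu$ vanishes at the simple zero of $h$, so $\mu$
is smooth. We have $(\mu h)'=-\beta\mu(1-h^2)$. The function
$u=\exp\big(b\int_0^Zh\big)$ decays at depth and satisfies $u'(0)=0$.
Moreover,
\[
(\mu u')'=\mu\big(b^2h^2-\beta b(1-h^2)\big)u=(\mu k^2-\rho\omega^2)u .
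\]
As $u$ is positive, it belongs to the lowest eigenvalue.
\end{proof}

\appendix
\section{Analytic curves}\label{app}

Here, we collect the facts about analytic curves used in the main text.
A general reference is \cite{Ch}.

\medskip\noindent\textbf{(A1) Compactness.}
Let $F_i\to F\not\equiv0$ locally uniformly on $\C^2$, and let
$\mathcal A_i\le\dv F_i$ be effective divisors. Then a subsequence
converges to an effective divisor $\mathcal A\le\dv F$. The supports
converge locally, and sums converge to sums. This follows from the
Weierstrass preparation theorem and Montel's theorem. In particular, if
all $\mathcal A_i$ meet a compact set, then they accumulate at every
point of some component of $\{F=0\}$ that meets this set.

\medskip\noindent\textbf{(A2) Families of algebraic functions.}
A holomorphic function $\varphi(x)$ on a disc satisfies a polynomial
equation of degree at most $d$ if and only if the Wronskian of the
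monomials $x^i\varphi^j$, $i+j\le d$, vanishes identically. This property
passes to locally uniform limits. Let $\varphi_s$ depend holomorphically
on $s$ in a connected open subset of $\C$, and suppose that it is
algebraic for uncountably many $s$. Then one of the Wronskians vanishes
for all $s$. So every $\varphi_s$ is algebraic, of bounded degree. The
derivatives $\partial_s^j\varphi_s$ are algebraic too, since they are
limits of difference quotients of bounded degree.

\medskip
The last fact is of a classical type; compare Sibony and Wong \cite{SW}.

\begin{lemma}\label{lem:alg}
Let $F\not\equiv0$ be holomorphic and of exponential type on $\cX$. Let
$\mathcal A$ be a union of components of its zero set. If $\mathcal A$
meets uncountably many generators in finite sets, then it is algebraic.
\end{lemma}

\begin{proof}
The generators form a compact connected Riemann surface $\Gamma$. We call
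a generator exceptional if $\kappa_1$ or the lowest homogeneous part of
$F$ vanishes on it. There are finitely many of these. Any generator
contained in $\mathcal A$ is exceptional, and we remove such components.
For a non-exceptional $q\in\Gamma$ and $j\ge2$, we set
\[
s_j(q)=\sum\kappa_1(x)^{-j}.
\]
The sum runs over the points $x\ne0$ of $\mathcal A$ on $q$, with
intersection multiplicities.

By Jensen's formula, the number of these points with $|x|\le t$ is
$\mathcal O(t)$, locally uniformly in $q\in\Gamma$. So $s_j$ is
holomorphic. Near an exceptional generator, the points that approach the
origin are the roots of a Weierstrass polynomial in a linear coordinate
along the generators. Hence $s_j$ is meromorphic on $\Gamma$.

For some $d$, infinitely many generators carry at most $d$ points. The
Hankel determinants $\det(s_{2+i+j})_{i,j=0}^{l}$, $l\ge d$, vanish on
these generators, and therefore vanish identically. By Kronecker's
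criterion, the function
\[
\sum_{j\ge0}s_{j+2}\,t^j=\sum_x\frac{\kappa_1(x)^{-2}}{1-t/\kappa_1(x)}
\]
is rational with at most $d$ poles. So every non-exceptional generator
carries at most $d$ points, and these are simple for all but countably
many generators. We apply Newton's identities to $s_2,s_4,\dots,s_{2d}$.
They show that, on $\mathcal A$, the function $\kappa_1^{-2}$ satisfies a
monic equation of degree $d$ whose coefficients are rational functions on
$\Gamma$. Thus $\mathcal A$ is algebraic.
\end{proof}

\end{document}
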